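\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Non-vanishing of $p$-adic heights]{Non-vanishing of $p$-adic heights of generalized Heegner cycles on almost every branch}
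\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an ordinary newform of even weight without complex multiplication, and let $K$ be an imaginary quadratic field satisfying the Heegner hypothesis. For split $p$ outside a finite set, and for $100\%$ of the ring class characters $\eta$ of order $p$, we prove that the generalized Heegner classes in the anticyclotomic tower twisted by $\eta$ have non-zero cyclotomic $p$-adic height, with finitely many exceptions. Their $p$-adic $L$-functions thus have simple zeros, and Perrin-Riou's $p$-adic Bloch--Kato conjecture holds for them. This follows from a theorem on ordinary symplectic Galois representations of any dimension, which also applies to abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $2r\ge 2$ on $\Gamma_0(N)$, with $N\ge3$. Let $K$ be an imaginary quadratic field of odd discriminant $D<-3$ in which every prime factor of $N$ splits. Let $p\nmid N$ be a prime which splits in $K$ and at which $f$ is ordinary, for a chosen embedding $\bar\Q\to\bar\Q_p$. We write $V_f$ for the self-dual twist of the $p$-adic representation of $f$. Finally, let $\chi$ be an unramified Hecke character of $K$ of infinity type $(k,-k)$ with $|k|<r$, viewed as a $p$-adic character of $G_K$.

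For each ring class character $\rho$ of conductor prime to $N$, the root number of $f\otimes\chi\rho$ is $-1$, and the generalized Heegner cycles of \cite{BDP} give a class
\[z_{\chi\rho}\in H^1_f(K,V_f\otimes\chi\rho);\]
see \cite{CH}. The $p$-adic Gross--Zagier formula expresses the cyclotomic height $\langle z_{\chi\rho},z_{(\chi\rho)^{-1}}\rangle$ as a multiple of the central derivative of the cyclotomic $p$-adic $L$-function $L_p(f\otimes\chi\rho)$. It was proved in increasing generality by Perrin-Riou \cite{PR1}, Nekov\'a\v{r} \cite{N1}, Shnidman \cite{Sh} and Disegni \cite{D}.

The applications of the formula to Selmer groups, such as \cite[Theorem 2]{Sh}, assume that its two sides are non-zero. Non-degeneracy of the height pairing is expected \cite{Sc}, but there is no positivity to appeal to, and the transcendence argument of \cite{Be} requires complex multiplication. A weaker conjecture predicts that the height is non-zero \emph{generically} in an anticyclotomic tower (see \cite{PR2,MR1} for elliptic curves). This too is open for non-CM forms. We prove it for a set of towers of density one.

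\subsection{Branches of the anticyclotomic tower}
Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension of $K$. A ring class character $\eta$ of conductor prime to $p$ determines a \emph{branch}, the family of characters $\chi\eta\psi$ with $\psi$ a character of $\Gamma$. Let $\cX(X)$ be the set of ring class characters $\eta$ with $\eta^p=1$ whose conductor is at most $X$ and prime to $pND$. A property holds for $100\%$ of $\eta$ if the proportion of $\cX(X)$ having it tends to $1$ as $X\to\infty$.

\begin{theorem}\label{main}
Suppose that $f$ does not have complex multiplication, and that $p$ lies outside a finite set depending only on $f$ and $K$. Then for $100\%$ of $\eta$, the following hold for all but finitely many finite order characters $\psi$ of $\Gamma$.
\begin{enumerate}
\item The height $\langle z_{\chi\eta\psi},z_{(\chi\eta\psi)^{-1}}\rangle$ is non-zero.
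\item The order of vanishing of $L_p(f\otimes\chi\eta\psi)$ at the centre and the dimension of $H^1_f(K,V_f\otimes\chi\eta\psi)$ are both equal to $1$, as Perrin-Riou's $p$-adic Bloch--Kato conjecture predicts.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem does not decide the conjecture on a prescribed branch, such as $\eta=1$. It also does not locate the finitely many excluded $\psi$.
\end{remark}

\subsection{Symplectic representations}
The proof that the height pairing is non-degenerate makes no use of modularity. For the general statement, let $K$ be any imaginary quadratic field, of discriminant $D$ and class number $h$. Let $p\ge5$ be a prime not dividing $h$, and let $N\ge1$ be such that every prime factor of $pN$ splits in $K$. Let $\cO$ be the ring of integers of a finite unramified extension of $\Q_p$, with residue field $\F$.

Let $T$ be a free $\cO$-module of rank $2g$ with a continuous action of $G_\Q$, unramified outside $pN$, and with a perfect alternating equivariant pairing $T\times T\to\cO(1)$. Put $V=T[1/p]$ and $\bar T=T/pT$. Let $\chi:G_K\to\cO^\times$ be anticyclotomic and unramified outside $p$. We assume:
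\begin{itemize}
\item[(ord)] $T$ has a Lagrangian direct summand $T^+$ which is stable under $G_{\Q_p}$.
\item[(irr)] $G_{K^{\rm ab}}$ acts absolutely irreducibly on $\bar T$, and one of its elements acts as $-1$.
\item[(reg)] There is $\tau\in G_\Q\smallsetminus G_K$ whose cyclotomic character is $-1$ modulo $p$ but not modulo $p^2$, and such that $1$ is an eigenvalue of $\tau^2$ on $\bar T$ of algebraic multiplicity exactly two.
\end{itemize}
For a character $\rho$ of $G_K$, Nekov\'a\v{r} \cite{N2} attaches to $T^+$ a Selmer group and a cyclotomic height pairing
\begin{equation}\label{height}
\tilde H^1_f(K,V\otimes\rho)\times\tilde H^1_f(K,V\otimes\rho^{-1})\to\bar\Q_p .
\end{equation}
In Theorem \ref{main} and Corollary \ref{abvar} these are the Bloch--Kato groups and, up to sign, the usual height pairing \cite[\S\S9.6, 11.3, 12.5]{N2}.

\begin{theorem}\label{general}
There is $d_0\in\{0,1\}$ with the following property. For $100\%$ of $\eta$, and for all but finitely many continuous characters $\psi:\Gamma\to\bar\Q_p^\times$, the space $\tilde H^1_f(K,V\otimes\chi\eta\psi)$ has dimension $d_0$ and the pairing \eqref{height} is non-degenerate for $\rho=\chi\eta\psi$.
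\end{theorem}

\subsection{Application to abelian varieties}
Since no Euler system is involved, Theorem \ref{general} gives information about ranks as well as heights in higher dimension.

\begin{corollary}\label{abvar}
Let $A/\Q$ be a principally polarized abelian variety of dimension $g$, with good ordinary reduction at $p\ge5$ and with $\Gal(\Q(A[p])/\Q)={\rm GSp}_{2g}(\F_p)$. Suppose that $p$ and the primes of bad reduction split in $K$, and that $p\nmid h$. Then for $100\%$ of $\eta$ and all but finitely many $\psi$ of finite order, $H^1_f(K,V_pA\otimes\eta\psi)$ has dimension at most one, and the cyclotomic height pairing on it is non-degenerate.
\end{corollary}

\subsection{Related work}
Generic non-vanishing of the classes $z_{\chi\rho}$ themselves is due to Cornut and Vatsal in weight two, and to Castella and Hsieh \cite{CH} in general. Generic non-vanishing of heights was proved by Rubin for CM elliptic curves \cite[Appendix]{AH}, and by Burungale and Disegni for CM abelian varieties \cite{BuD}. Disegni \cite{D} treats CM motives of higher weight, and also Hida families through a rank zero elliptic curve with split multiplicative reduction. At non-ordinary primes one can instead compare the heights attached to the two Frobenius eigenvalues \cite{BPS,AKS}. This gives no information about the ordinary height.

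Our proof draws on several existing ideas. That local heights at bad primes have denominators goes back to Mazur and Tate \cite{MT}. The description of leading terms by Bockstein maps comes from \cite{BD,N2}, and transverse local conditions come from the theory of Kolyvagin systems \cite{MR2}. Following Selmer ranks one prime at a time is the method of Swinnerton-Dyer \cite{SD} and of Klagsbrun, Mazur and Rubin \cite{KMR}. We divide conductors into boxes as Smith does \cite{Sm}.

\subsection{Proof outline}
In Section \ref{algL} we attach to $\eta$ an algebraic $p$-adic $L$-function $\Delta_\eta(t,s)$, where $t$ is the anticyclotomic variable and $s$ the cyclotomic one. The aim is to show that $s^2\nmid\Delta_\eta$.

In Section \ref{leading} we expand $\Delta_\eta$ in $s$ and $\zeta_p-1$. The leading term depends only on a Selmer group over the field $\F((t))$. When this group is spanned by a single class $\kappa$, the coefficient that we need is a sum of local terms $\sum_q a_q^{-1}Q_q(\kappa)$. Here $a_q\in\F_p^\times$ describes $\eta$ at $q$, and $Q_q$ is a quadratic form. The sum is non-zero for nearly all $\eta$ of a given conductor, provided that the $Q_q(\kappa)\in\F((t))$ take many distinct values.

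The difficulty is that $\kappa$ involves the spins of the primes $q$, in the sense of \cite{FIMR}, which the Chebotarev theorem does not control. In Section \ref{adding} we show that when a prime is added, Frobenius data still confine the new class to a projective line. Three equal values $Q_q(\kappa)$ form a condition of codimension two, which a general line avoids. Section \ref{proofs} deduces the theorems from an equidistribution statement, and that statement is proved unconditionally in Section \ref{equi}.

\section{The algebraic $p$-adic $L$-function}\label{algL}

We work in the setting of Theorem \ref{general}. Let $\mathcal P$ be the set of primes $q\nmid pND$ with $q\equiv\left(\frac Dq\right)\pmod p$. Since $p\nmid h\cdot\#\cO_K^\times$, the conductors $c$ of our characters are the squarefree products of primes in $\mathcal P$. A character of conductor $c$ is determined by its restrictions to inertia, and these may be chosen freely, in $p-1$ ways for each $q\mid c$.

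\subsection{Selmer complexes}
Let $\zeta$ be a primitive $p$-th root of unity, and put $\lambda=\zeta-1$ and $R=\cO[\zeta][[t,s]]$. Let
\[\Psi:G_K\to(1+t)^{\Z_p},\qquad \Xi:G_\Q\to(1+s)^{\Z_p}\]
be the tautological characters of the anticyclotomic and cyclotomic $\Z_p$-extensions. Recall that $\Psi$ has infinite image on the decomposition group at any prime of $K$ which is split over $\Q$.

For $\eta$ of conductor $c$, put $\mathbf T=T\otimes_\cO R(\chi\eta\Psi\Xi)$ and define $\mathbf T^+$ similarly. Let $G_{K,pNc}$ be the Galois group of the maximal extension of $K$ unramified outside $pNc$, and set
\[C_\eta={\rm Cone}\Big(R\Gamma(G_{K,pNc},\mathbf T)\to\bigoplus_{v\mid p}R\Gamma(K_v,\mathbf T/\mathbf T^+)\Big)[-1].\]
No condition is imposed at the primes dividing $Nc$. This is a perfect complex whose formation commutes with base change \cite{N2}. Its Euler characteristic is zero by Tate's formulas. Modulo the maximal ideal of $R$ it has no $H^0$ and no $H^3$, by (irr) and Poitou--Tate duality. Hence $C_\eta$ is represented by a square matrix placed in degrees $1$ and $2$. We denote its determinant, which is well defined up to a unit, by $\Delta_\eta\in R$.

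\begin{proposition}\label{specialize}
If $\ord_s\Delta_\eta=d_0\in\{0,1\}$, then the conclusion of Theorem \ref{general} holds for $\eta$.
\end{proposition}

\begin{proof}
By Weierstrass preparation, $\Delta_\eta(\psi,s)$ vanishes to order $d_0$ at $s=0$ for all but finitely many $\psi$. The local cohomology of $V\otimes\chi\eta\psi$ vanishes at primes dividing $c$, where inertia acts through $\eta$. It vanishes at primes dividing $N$ for all but finitely many $\psi$, since these primes are split.

For the remaining $\psi$, the complex $C_\eta$ specializes to Nekov\'a\v{r}'s Selmer complex of the cyclotomic deformation of $V\otimes\chi\eta\psi$ over $\bar\Q_p[[s]]$. By the theory of elementary divisors, this complex is acyclic if $d_0=0$, and is multiplication by $s$ on a free module of rank one if $d_0=1$. So $\tilde H^1_f$ has dimension $d_0$, and the Bockstein map $\tilde H^1_f\to\tilde H^2_f$ is bijective. The height pairing is by definition this map followed by a duality isomorphism \cite[\S11.1]{N2}.
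\end{proof}

\subsection{Reduction modulo $p$}
Put $\Omega=\F[[t]]$ and $E=\F((t))$, and define
\[W_0=\bar T\otimes_\F\Omega(\chi\Psi),\qquad M_0={\rm Ind}_K^\Q W_0,\qquad W=W_0\otimes_\Omega E,\qquad M=M_0\otimes_\Omega E.\]
We identify the cohomology of $W$ over $K$ with that of $M$ over $\Q$, locally and globally, by Shapiro's lemma. The restriction of $M$ to $G_K$ is the sum of $W$ and its conjugate. These are absolutely irreducible and not isomorphic, so $M$ is absolutely irreducible. Let $J\in\End(M)$ be $1$ on the first summand and $-1$ on the second.

The induction of an anticyclotomic character preserves a symmetric form for which its two $G_K$-stable summands are isotropic. Thus $M$ has an alternating pairing $\langle\ ,\ \rangle$ with values in $E(1)$, for which $J$ is skew-adjoint. The resulting local Tate pairings $(\ ,\ )$ on $H^1(\Q_q,M)$ are symmetric.

Let $v$ be a split prime of $K$. Some element of $G_{K_v}$ has all its eigenvalues on $W$ outside $\bar\F$. So every local subquotient of $W$ has trivial $H^0$ and $H^2$ at $v$, and has trivial $H^1$ as well if $v\nmid p$.

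If $q$ is inert in $K$, then $\chi\Psi$ is trivial on $G_{K_q}$. We write $\phi_q\in G_\Q$ for a Frobenius element and set $e_q=\dim_\F\bar T^{\phi_q^2=1}$.

\begin{definition}
A prime $q\in\mathcal P$ is \emph{active} if it is inert in $K$ and $e_q>0$. It is \emph{regular} if $\phi_q$ satisfies the conditions imposed on $\tau$ in (reg). The \emph{type} of an active prime records $e_q$ and whether $q$ is regular.
\end{definition}

At a prime of $\mathcal P$ which is not active, all local cohomology of $M$ vanishes. At an active prime, $\phi_q$ is a symplectic similitude of $\bar T$ with multiplier $-1$. Its $(-1)$-eigenspace is therefore dual to its coinvariants, and $e_q$ is even. For regular $q$ the eigenvalues $1$ and $-1$ are both simple, so $q$ is active and $e_q=2$. Regular primes have positive density.

For each active $q$, fix a ramified character $\theta_q:G_{K_q}\to\F_p$ which is trivial on $\Q_q^\times$ under the reciprocity map. It is unique up to a scalar, and conjugation by $\phi_q$ changes its sign. Let $\xi:G_\Q\to\F_p$ be defined by $\Xi\equiv1+s\xi \pmod{p,s^2}$. Inside $H^1(K_q,W)$, let $U_q$ be the unramified subspace, and let
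\[Y_q=\theta_q\cup H^0(K_q,W)\]
be the transverse subspace.

\begin{lemma}\label{local}
Let $q$ be active.
\begin{enumerate}
\item $H^1(K_q,W)=U_q\oplus Y_q$, and both summands are Lagrangian of dimension $e_q$.
\item Cup product with $\theta_q$ kills $Y_q$ and maps $U_q$ isomorphically onto $H^2(K_q,W)$. Cup product with $\xi$ kills $U_q$.
\item Define $\partial_q:Y_q\to U_q$ by $\theta_q\cup\partial_qy=\xi\cup y$, and put $Q_q(y)=(\partial_qy,y)$. If $q$ is regular, then $Q_q$ is a non-degenerate binary quadratic form.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $H^0$, $H^1$ and $H^2$ have dimensions $e_q$, $2e_q$ and $e_q$. Restriction to inertia shows that $Y_q$ has dimension $e_q$ and meets $U_q$ trivially. We have $\theta_q\cup\theta_q=0$, and the product of two unramified classes is zero. The product of $\theta_q$ with a non-zero unramified character is non-zero, so local duality shows that $\theta_q\cup$ is injective on $U_q$. This proves (2).

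To compute Tate pairings, restrict $M$ to $G_{K_q}$, which multiplies them by $2$. The elements of $Y_q$ become the classes $\theta_q\cup y$ with $y\in M^{\phi_q=-1}$. Hence $Y_q$ is isotropic, which completes (1). In this description the map $\theta_q\cup$ of (2) becomes cup product with $\theta_qJ$. It follows that $\partial_q(\theta_q\cup y)=-\xi\cup Jy$.

If $q$ is regular, then $\xi(\phi_q)\ne0$, so $Q_q(\theta_q\cup y)$ is a non-zero multiple of $\langle Jy,y\rangle$. The form $\langle Jy,y'\rangle$ is symmetric. The map $J$ carries $M^{\phi_q=-1}$ onto $M^{\phi_q=1}$. These two spaces are in duality, because $\phi_q$ is semisimple on its generalized $\pm1$-eigenspaces. This proves (3).
\end{proof}

We write $u_q(\kappa)\in U_q$ and $y_q(\kappa)\in Y_q$ for the local components of a global class $\kappa$, and abbreviate $Q_q(y_q(\kappa))$ to $Q_q(\kappa)$.

\subsection{Transverse Selmer groups}
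For a squarefree product $n$ of active primes, put $\mathcal H(n)=H^1(G_{K,pNn},W)$. Let $\Sel(n)\subset\mathcal H(n)$ consist of the classes which come from $W^+$ at the primes above $p$ and which lie in $Y_q$ at each $q\mid n$. Put
\[d(n)=\dim_E\Sel(n).\]
Over $\Q$, each of these local conditions is its own annihilator. We shall use two consequences of Poitou--Tate duality, obtained by passing to the limit over $M_0/t^jM_0$ (see \cite[\S2.3]{MR2}). The first is \emph{reciprocity}: the local pairings of two global classes sum to zero. The second is that if the conditions are removed at a finite set of primes, then the image of the enlarged Selmer group in the sum of the local groups at those primes is Lagrangian.

\section{The leading term}\label{leading}

Let $\eta$ have conductor $c$, and let $n$ be the product of the active primes dividing $c$. A ring class character is trivial on $\Q_q^\times$. So for $q\mid n$ we have $\eta|_{G_{K_q}}=\zeta^{a_q\theta_q}$, with $a_q\in\F_p^\times$.

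\begin{theorem}\label{criterion}
\leavevmode
\begin{enumerate}
\item If $\Sel(n)=0$, then $\ord_s\Delta_\eta=0$.
\item If $\Sel(n)=E\kappa$ and
\begin{equation}\label{residue}
\sum_{q\mid n}a_q^{-1}Q_q(\kappa)\ne0,
\end{equation}
then $\ord_s\Delta_\eta=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ be the localization of $R$ at the prime $\m=(\lambda,s)$. It is a regular local ring of dimension two with residue field $E$, and its graded ring is $E[\lambda,s]$. As $p\in\m^2$, the ring $A/\m^2$ is an $E$-algebra with basis $1,\lambda,s$.

The group $H=H^1(C_\eta\otimes E)$ is the Selmer group of $W$ with no condition at $n$. In both cases, no non-zero class of $\Sel(n)$ is locally trivial at every $q\mid n$. Hence $H$ embeds as a Lagrangian subspace of $\bigoplus_{q\mid n}H^1(K_q,W)$, and its dimension is $e=\sum_{q\mid n}e_q$.

The group $H^2(C_\eta\otimes E)$ has the same dimension. It surjects onto $H^2(G_{K,pNc},W)$, because the local $H^2$ vanishes at $p$. The latter group surjects onto $\bigoplus_{q\mid n}H^2(K_q,W)$, by Poitou--Tate duality and (irr). Counting dimensions and using Lemma \ref{local}, we obtain
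\begin{equation}\label{H2}
H^2(C_\eta\otimes E)\cong\bigoplus_{q\mid n}H^2(K_q,W)\cong\bigoplus_{q\mid n}U_q .
\end{equation}

A minimal complex representing $C_\eta\otimes A$ is an $e\times e$ matrix with entries in $\m$. Its reduction modulo $\m^2$ is the connecting map
\[H\to H^2(C_\eta\otimes E)\otimes_E\m/\m^2.\]
Connecting maps commute with localization, so by \eqref{H2} we may compute this one locally. The restriction of $\mathbf T\otimes A/\m^2$ to $G_{K_q}$ is the twist of $W$ by $1+\lambda a_q\theta_q+s\xi$. Its connecting map is cup product with $\lambda a_q\theta_q+s\xi$. By Lemma \ref{local}, the image of $\Delta_\eta$ in $\m^e/\m^{e+1}$ is therefore a non-zero multiple of
\[F(\lambda,s)=\det\Big(H\to\bigoplus_{q\mid n}U_q,\quad x\mapsto\big(\lambda u_q(x)+s\,a_q^{-1}\partial_qy_q(x)\big)_q\Big).\]
The map $u=(u_q)_q$ has kernel $\Sel(n)$. In case (1) it is bijective, so $s\nmid F$ and $s\nmid\Delta_\eta$.

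In case (2) the image of $u$ is a hyperplane. By reciprocity it is the annihilator of $(y_q(\kappa))_q$. The coefficient of $\lambda^{e-1}s$ in $F$ is non-zero exactly when $(a_q^{-1}\partial_qy_q(\kappa))_q$ lies outside this hyperplane, and that is condition \eqref{residue}. Thus $s^2\nmid\Delta_\eta$.

It remains to see that $s\mid\Delta_\eta$ in case (2). Let $\iota$ be the involution of $A$ given by $1+s\mapsto(1+s)^{-1}$. Over $A[1/\lambda]$, the local complexes at the primes dividing $Nc$ are acyclic. Duality for Selmer complexes \cite[\S6.3]{N2}, together with complex conjugation, therefore identifies the dual of $C_\eta$, shifted by $3$, with $C_\eta^\iota$. So $\Delta_\eta^\iota=\mu\Delta_\eta$ for a unit $\mu$ of $A[1/\lambda]$. Comparing $\lambda$-adic valuations gives $\mu\in A^\times$.

Taking leading terms, we get $F(\lambda,-s)=\bar\mu F(\lambda,s)$, and the coefficient of $\lambda^{e-1}s$ shows that $\bar\mu=-1$. Now $(1-\mu)\Delta_\eta=\Delta_\eta-\Delta_\eta^\iota$ is divisible by $s$, and $1-\mu$ is a unit.
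\end{proof}

\section{Adding a prime to the conductor}\label{adding}

Let $H$ be an $E$-vector space of dimension at most $\max(7,2g)$, and let $e\le2g$. We call a subset $Z\subset\Hom(H,E^e)$ \emph{thin} if it is stable under ${\rm GL}_e(E)$ and lies in the zero set of a non-zero polynomial of degree at most $D_0$. Here $D_0$ is a constant depending only on $g$, chosen large enough for the three lemmas below.

\begin{definition}
Let $m$ be a squarefree product of active primes, and consider active primes $q\nmid m$ of a given type. A statement holds for $q$ \emph{general over $m$} if there are a subspace $H\subset\mathcal H(m)$ and a thin set $Z\subset\Hom(H,E^{e_q})$, both independent of $q$, such that the statement holds whenever $u_q|_H\notin Z$.
\end{definition}

This does not depend on a basis of $U_q$, since $Z$ is stable under ${\rm GL}_{e_q}(E)$.

\begin{lemma}\label{drop}
For every active $q\nmid m$ we have $d(mq)\equiv d(m)\pmod2$ and $d(mq)\le d(m)+e_q$. For $q$ general over $m$ we have $d(mq)\le|d(m)-e_q|$.
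\end{lemma}

\begin{proof}
Remove the condition at $q$, and let $\Lambda$ be the Lagrangian image of the resulting group in $U_q\oplus Y_q$. Then
\[d(mq)-d(m)=\dim(\Lambda\cap Y_q)-\dim(\Lambda\cap U_q).\]
The Lagrangians $U_q$ and $Y_q$ are complementary and have even dimension. They thus lie in the same component of the orthogonal Grassmannian, which gives the congruence.

The space $\Lambda\cap U_q$ is $u_q(\Sel(m))$. If it has dimension $b$, then $\Lambda\cap Y_q$, which annihilates it, has dimension at most $e_q-b$. So $d(mq)\le d(m)+e_q-2b$. For the last claim, take $H\subset\Sel(m)$ of dimension $\min(d(m),e_q)$, and let $Z$ be the set of maps which are not injective.
\end{proof}

We let $d_0\in\{0,1\}$ be the common parity of the integers $d(m)$. The next lemma is the main step when $d_0=1$.

\begin{lemma}\label{odd}
Suppose that $d(m)=1$, and let $q_1,q_2,q_3$ be distinct regular primes dividing $m$. For regular $q$ general over $m$, the group $\Sel(mq)$ is a line $E\kappa$, and the three values $Q_{q_i}(\kappa)$ are not all equal.
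\end{lemma}

\begin{proof}
Write $\Sel(m)=E\kappa_0$. Let $H$ be obtained from $\Sel(m)$ by removing the conditions at $q_1,q_2,q_3$. Its local image at these primes is Lagrangian, so $\dim H\ge6$. The kernel of $H\to\bigoplus U_{q_i}$ is $E\kappa_0$, so $\dim H\le7$. Let $H'\subset H^*$ be the annihilator of $\kappa_0$, which has dimension at least $5$. Define
\[\pi:\bigoplus_{i=1}^3Y_{q_i}\to H',\qquad \pi(y)(x)=\sum_i(u_{q_i}(x),y_i).\]

Let $\cC\subset\bigoplus Y_{q_i}$ be the cone $Q_{q_1}(y_1)=Q_{q_2}(y_2)=Q_{q_3}(y_3)$. The three forms are non-zero and involve disjoint variables, so $\cC$ is a complete intersection of two quadrics in $E^6$. Polynomials of degree at most $a$, taken modulo these two quadrics, form a space of dimension $O(a^4)$, with an absolute constant. Polynomials of degree at most $a$ on $H'$ form a space of dimension $\gg a^5$. Hence there is a non-zero polynomial $P$ on $H'$, of absolutely bounded degree, which vanishes on $\pi(\cC)$.

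For $\ell\in\Hom(H,E^2)$, define $\varphi_\ell\in H'$ by $\varphi_\ell(x)=\det(\ell(\kappa_0),\ell(x))$. The map $\ell\mapsto\varphi_\ell$ is quadratic and surjective. So $P(\varphi_\ell)$ is a non-zero polynomial in $\ell$, and
\[Z=\{\ell:\varphi_\ell\in\pi(\cC)\}\]
is thin. It contains every $\ell$ with $\ell(\kappa_0)=0$.

Now suppose that $\ell=u_q|_H$ is not in $Z$. Then $u_q(\kappa_0)\ne0$, and the proof of Lemma \ref{drop} shows that $\Sel(mq)$ is a line $E\kappa$. We have $y_q(\kappa)\ne0$, since otherwise $\kappa$ would be a class of $\Sel(m)$ which is trivial at $q$. Put $y=(y_{q_i}(\kappa))_i$. Reciprocity gives
\[(\ell(x),y_q(\kappa))+\pi(y)(x)=0\qquad(x\in H).\]
Taking $x=\kappa_0$, we see that $y_q(\kappa)$ spans the annihilator of $\ell(\kappa_0)$. The first term is therefore a non-zero constant times $\varphi_\ell(x)$, and $\varphi_\ell$ is a multiple of $\pi(y)$. As $\ell\notin Z$, we conclude that $y\notin\cC$.
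\end{proof}

When $d_0=0$, adding a prime can raise $d(m)$ from $0$ to $2$, again for reasons of spin. We deal with this by comparing two conductors.

\begin{lemma}\label{even}
Suppose that $d_0=0$. Let $q_1,q_2\nmid m$ be distinct regular primes with $d(mq_1)\le2$ and $d(mq_2)\le2$. For regular $q$ general over $mq_1q_2$, at least one of $d(mq_1q)$ and $d(mq_2q)$ is zero.
\end{lemma}

\begin{proof}
If some $d(mq_i)$ equals $2$, we apply Lemma \ref{drop}. So assume that both are zero. Let $H$ be obtained from $\Sel(m)$ by removing the conditions at $q_1$ and $q_2$. It embeds as a Lagrangian in the sum of the two local groups, where it is complementary to each of the Lagrangians
\[\Lambda_1=Y_{q_1}\oplus U_{q_2},\qquad\Lambda_2=U_{q_1}\oplus Y_{q_2}.\]
The Tate pairing identifies each $\Lambda_i$ with $H^*$. The perfect pairing $\Lambda_1\times\Lambda_2\to E$ then becomes a non-degenerate bilinear form $\beta$ on $H^*$. Let $Z$ be the set of $\ell\in\Hom(H,E^2)$ such that $\beta$ vanishes on the image of the transpose $\ell^*$. This set is thin.

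Suppose that both groups $\Sel(mq_iq)$ are non-zero, and put $\ell=u_q|_H$. Each group has even dimension and injects into $Y_q$, so it maps isomorphically onto $Y_q$. Given $y_1,y_2\in Y_q$, choose $\kappa_i\in\Sel(mq_iq)$ with $y_q(\kappa_i)=y_i$. Reciprocity with $H$ shows that the image of $\kappa_i$ in $\Lambda_i\cong H^*$ is $-\ell^*y_i$. In the reciprocity law for $\kappa_1$ and $\kappa_2$, only $q_1$ and $q_2$ contribute. Thus $\beta(\ell^*y_1,\ell^*y_2)=0$, and $\ell\in Z$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}\label{proofs}

Fix $\delta\in(0,1)$ and put $\cL=\log X$. A prime is \emph{large} if it exceeds $\exp(\cL^\delta)$, and \emph{small} otherwise. We cover $(\exp(\cL^\delta),X]$ by $O(\cL^3)$ consecutive intervals of the form $(x,(1+\cL^{-2})x]$. The word \emph{interval} will always mean one of these. The following result is proved in the last section.

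\begin{proposition}\label{chebotarev}
Fix $\varepsilon>0$. For all large $X$ there is a set $\cE$ of squarefree integers $b\le4X^2$ with the following properties.
\begin{enumerate}
\item $\sum_{b\in\cE}(p-1)^{\omega(b)}/b=o(1)$, and $\#\cE\le\exp(O(\cL^{1-\delta}\log\cL))$.
\item Let $m\le4X^2$ be a squarefree product of active primes which is divisible by no element of $\cE$. Let $I$ be an interval containing no prime factor of $m$, and fix a type. A statement which holds for $q$ general over $m$ holds for all but a proportion $\varepsilon$ of the primes $q\in I$ of that type.
\end{enumerate}
\end{proposition}

We call an integer \emph{typical} if it is divisible by no element of $\cE$. Divisors of typical integers are typical.

\subsection{The shape of a conductor}
The set $\mathcal P$ has density $1/(p-1)$, and each conductor $c$ carries $(p-1)^{\omega(c)}$ characters. So $\#\cX(X)\asymp X$, by Wirsing's theorem \cite{W}. It follows that the proportion of $\eta\in\cX(X)$ with $b\mid c$ is $\ll(p-1)^{\omega(b)}/b$. Moreover, for bounded real numbers $z_q\ge0$, the mean value estimate \cite[Theorem 01]{HT} gives
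\begin{equation}\label{mean}
\frac1{\#\cX(X)}\sum_{\eta\in\cX(X)}\prod_{q\mid c}z_q\ll\exp\Big((p-1)\sum_{q\in\mathcal P,\ q\le X}\frac{z_q-1}q\Big).
\end{equation}

Let $\alpha/(p-1)$ be the density of the regular primes, and choose $\delta$ so that $4^g\delta<\alpha(1-\delta)/2$. Let $\omega_{\rm s}$ be the number of small prime factors of $c$, and let $\omega_{\rm r}$ be the number of large regular ones. We claim that $100\%$ of $\eta$ satisfy the following conditions, where $o(1)$ is a suitable function of $X$.
\begin{enumerate}
\item[(a)] $4^{g\omega_{\rm s}}2^{-\omega_{\rm r}}=o(1)$.
\item[(b)] $c$ has a regular prime factor greater than $\exp(\cL^{1-\delta/2})$.
\item[(c)] No interval contains two prime factors of $c$.
\item[(d)] $c$ is typical.
\end{enumerate}
By \eqref{mean}, the average of the quantity in (a) is $\ll\cL^{4^g\delta-\alpha(1-\delta)/2}$, and (b) fails for a proportion $\ll\cL^{-\alpha\delta/2}$. The proportion failing (c) is $\ll\sum_I(\sum_{q\in I}1/q)^2\ll\cL^{-2}\log\cL$. Condition (d) follows from Proposition \ref{chebotarev}(1).

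Given $c\le X$ satisfying (a)--(c), write $c=c_0q_1\cdots q_w$, where the $q_i$ are its large active prime factors. The \emph{box} of $c$ is obtained by fixing $c_0$ and letting each $q_i$ vary over the primes of its type in its interval. Distinct boxes are disjoint. All conductors in a box are at most $2X$ and carry the same number of characters. Since $\#\cX(2X)\ll\#\cX(X)$, it suffices to bound, uniformly over boxes, the probability that a character in the box has typical conductor and $\ord_s\Delta_\eta\ne d_0$.

\subsection{Proof of Theorem \ref{general}}
Fix an integer $B\ge3$ and $\varepsilon\le4^{-g-1}$. In a box the $q_i$ are independent random primes. By (a) and (b), for large $X$ we can number them so that the last $B+1$ are regular, and so that the interval of $q_{w-1}$ contains a prime greater than $\exp(\cL^{1-\delta/2})$. Let $m_0$ be the product of the active primes dividing $c_0$, and put $m_i=m_0q_1\cdots q_i$.

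\smallskip
\emph{Reducing the rank.} Let $S_i$ be the expectation of the random variable which is $2^{d(m_i)}$ when $m_i$ is typical and $0$ otherwise. Suppose that $m_i$ is typical, and put $d=d(m_i)$ and $e=e_{q_{i+1}}$, so that $2\le e\le 2g$. By Lemma \ref{drop} and Proposition \ref{chebotarev}, the conditional expectation of $2^{d(m_{i+1})}$ is at most
\[2^{|d-e|}+\varepsilon2^{d+2g}\le2^{d-1}+4^g.\]
So $S_{i+1}\le S_i/2+4^g$, and $S_i\le2^{d(m_0)-i}+2\cdot4^g$. We have $d(m_0)\le d(1)+2g\omega_{\rm s}$ and $w\ge\omega_{\rm r}$. Thus (a) gives $S_{w-B-1}\le3\cdot4^g$ for large $X$.

It follows that $m_{w-B-1}$ is typical with $d(m_{w-B-1})>2B$ with probability at most $3\cdot4^{g-B}$. We next apply Lemma \ref{drop} to the following $B$ primes, which are regular. Let $\mathcal A$ be the event that $m_{w-1}$ is typical and $d(m_{w-1})\le2$. We find that
\begin{equation}\label{eventA}
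\Pr(m_w\text{ is typical and }\mathcal A\text{ fails})\le3\cdot4^{g-B}+B\varepsilon.
\end{equation}

\smallskip
\emph{The case $d_0=1$.} On $\mathcal A$ we have $d(m_{w-1})=1$. Apply Lemma \ref{odd} to each triple among $q_{w-B},\dots,q_{w-1}$. Outside a proportion $B^3\varepsilon$ of the choices of $q_w$, the group $\Sel(m_w)$ is a line $E\kappa$, and the elements $Q_q(\kappa)$ with $q\mid m_w$ take at least $B/2$ distinct values. They then span an $\F_p$-subspace of $E$ of dimension $b\ge\log(B/2)/\log p$.

The class $\kappa$ depends only on the conductor. As $\eta$ varies with fixed conductor, the $a_q$ are independent and uniform in $\F_p^\times$. Choose $b$ primes whose values $Q_q(\kappa)$ are linearly independent over $\F_p$. Once the other $a_q$ are fixed, at most one choice of the remaining $b$ makes the sum \eqref{residue} vanish. By Theorem \ref{criterion}, we have $\ord_s\Delta_\eta=1$ outside a proportion $(p-1)^{-b}$ of these $\eta$.

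\smallskip
\emph{The case $d_0=0$.} For given $m=m_{w-2}$ and $q=q_w$, let $\sigma(m,q)$ be the proportion of choices $q'=q_{w-1}$ for which $\mathcal A$ holds and $d(mq'q)\ne0$. The expectation of $\sigma^2$ is the probability that two independent choices $q',q''$ both have this property.

The number of choices for $q'$ is $\gg\cL^{-3}\exp(\cL^{1-\delta/2})$. By Proposition \ref{chebotarev}(1), with probability $1-o(1)$ the prime $q'$ differs from $q''$ and divides no element of $\cE$. In that case $mq'q''$ is typical whenever $mq''$ is. Lemma \ref{even} and Proposition \ref{chebotarev}(2) now show that $\sigma^2$ has expectation at most $\varepsilon+o(1)$. By the Cauchy--Schwarz inequality,
\[\Pr(\mathcal A\text{ holds and }d(m_w)\ne0)\le\varepsilon^{1/2}+o(1).\]
When $d(m_w)=0$, Theorem \ref{criterion} gives $\ord_s\Delta_\eta=0$.

\smallskip
Combining either case with \eqref{eventA}, we see that the upper density of the $\eta$ with $\ord_s\Delta_\eta\ne d_0$ is
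\[\ll4^{-B}+B^3\varepsilon+\varepsilon^{1/2}+(p-1)^{-\log(B/2)/\log p},\]
with a constant independent of $B$ and $\varepsilon$. Letting $\varepsilon\to0$ and then $B\to\infty$ shows that this density is zero. Proposition \ref{specialize} completes the proof. \qed

\subsection{Modular forms and abelian varieties}

\begin{proof}[Proof of Theorem \ref{main}]
We exclude the primes which divide $6h(2r-1)!N\varphi(N)$ or ramify in the coefficient field of $f$. We also exclude those for which the residual image does not contain a conjugate of ${\rm SL}_2(\F_p)$. These are finite in number \cite{R}. Since $\chi^h$ takes values in $\Z_p^\times$, both $V_f$ and $\chi$ are defined over an unramified extension of $\Q_p$. Let $T\subset V_f$ be a stable lattice.

Condition (ord) holds because $f$ is ordinary, and (irr) holds because ${\rm SL}_2(\F_p)$ is perfect. By Dickson's classification, the image of $G_{K(\mu_p)}$ in ${\rm SL}(\bar T)$ has a perfect subgroup of index at most two, so it has no quotient of order $p$. Hence some element of $G_{K(\mu_p)}$ acts trivially on $\bar T$ and non-trivially on $\mu_{p^2}$. Its product with complex conjugation satisfies (reg). So Theorem \ref{general} applies.

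For each $\eta$, Castella and Hsieh prove that $z_{\chi\eta\psi}\ne0$ for all but finitely many finite order $\psi$ \cite[Theorem 6.3]{CH}. The same holds for the inverse characters. Thus $d_0=1$, these classes span the two spaces in \eqref{height}, and (1) follows from non-degeneracy.

The two classes are Abel--Jacobi images of CM points with coefficients in a local system (see \cite[\S4]{Sh}), so they are values of the Heegner functionals of \cite{D}. As $p\nmid N$, the representation is not exceptional. By \cite[Theorem B]{D}, the height pairing of any two such values is a multiple of the central derivative of $L_p(f\otimes\chi\eta\psi)$. This derivative is therefore non-zero. The central value is zero because the root number is $-1$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{abvar}]
Take $T=T_pA$ and $\chi=1$. The image of $G_{K^{\rm ab}}$ on $A[p]$ is the perfect group ${\rm Sp}_{2g}(\F_p)$, which gives (irr). Choose $\tau\notin G_K$ with cyclotomic character $p-1$ modulo $p^2$. After multiplying $\tau$ by an element of $G_{K^{\rm ab}}$, we may assume that its eigenvalues on $A[p]$ are $1$, $-1$ and $g-1$ pairs $2,-1/2$. This gives (reg).
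\end{proof}

\section{Equidistribution of Frobenius elements}\label{equi}

It remains to prove Proposition \ref{chebotarev}. The estimate must be uniform in $m$, in $H$ and in the thin set, even though $m$ may be much larger than $q$. We first reduce to extensions of bounded degree, and then show that few of those are badly behaved.

\subsection{Values of cocycles}
Let $L_j$ be the Galois extension of $\Q$ generated by $K(\mu_{p^2})$ and the fields cut out by $\bar T$, by $\chi\bmod p$ and by $M_0/t^jM_0$. Put $L_\infty=\bigcup L_j$.

The $\Omega$-module $H^1(G_{K,pNm},W_0)$ is torsion-free by (irr). Given $H\subset\mathcal H(m)$, choose a basis $\kappa_1,\dots,\kappa_l$ of the intersection of $H$ with this module. We represent the $\kappa_i$ by cocycles $G_\Q\to M_0$.

\begin{lemma}\label{image}
There is an integer $a$, independent of $m$ and $H$, such that the $\Omega$-span $\mathcal U$ of the vectors $(\kappa_i(\sigma))_i$, for $\sigma\in G_{L_\infty}$, contains $t^aM_0^l$.
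\end{lemma}

\begin{proof}
Since $M$ is absolutely irreducible, the $\Omega$-algebra generated by $G_\Q$ contains $t^a\End(M_0)$ for some $a$. The module $\mathcal U$ is stable under $G_\Q$. So it suffices to prove that $\End(M_0)\,\mathcal U=M_0^l$.

The left side has the form $M_0\otimes\Omega'$ for a submodule $\Omega'\subset\Omega^l$. If $\Omega'$ is proper, then some non-trivial $\F$-linear combination $\kappa$ of the $\kappa_i$ maps $G_{L_\infty}$ into $tM_0$. Its reduction modulo $t$ is then inflated from $\Gal(L_\infty/\Q)$. By (irr) this group has a central element acting as $-1$, so the reduction is a coboundary. Thus $\kappa$ is divisible by $t$, contrary to the choice of the $\kappa_i$.
\end{proof}

Choose $\gamma\in G_K$ which acts trivially on $\bar T$, with $\chi(\gamma)\equiv1\pmod p$ and $\Psi(\gamma)\ne1$. The element $\gamma+\gamma^{-1}-2$ of the group ring acts on $M_0$ as a non-zero scalar $z\in t\Omega$. Consequently every $G_\Q$-stable subgroup of $(M_0/t^jM_0)^l$ is a module over $\F_p[[z]]$.

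\begin{lemma}\label{zeros}
Given $n$ and $\varepsilon>0$, the following holds for all large $j$. Let $G\subset(\Omega/t^j)^n$ be an $\F_p[[z]]$-submodule whose $\Omega$-span contains $t^a(\Omega/t^j)^n$. Let $P\in\Omega[x_1,\dots,x_n]$ have degree at most $D_0$ and be non-zero modulo $t$. Then $P$ vanishes modulo $t^j$ on at most a proportion $\varepsilon/2$ of any coset of $G$.
\end{lemma}

\begin{proof}
Take $j>a$. By Nakayama's lemma, there are $n$ elements of $G$ which generate its $\Omega$-span, and lifts $v_1,\dots,v_n\in\Omega^n$ of them span a lattice containing $t^a\Omega^n$. The uniform measure on a coset of $G$ is invariant under $\sum\F_p[[z]]v_i$. So it suffices to bound, for each $v_0\in\Omega^n$, the Haar measure $\mu_j(P')$ of the set of $x\in\F_p[[z]]^n$ on which
\[P'(x)=P\big(v_0+\textstyle\sum x_iv_i\big)\]
vanishes modulo $t^j$.

The inverse change of variables has denominators at most $t^a$. Hence some coefficient of $P'$ has valuation at most $aD_0$. The polynomials over $\Omega$ of degree at most $D_0$ with this property form a compact set, on which $\mu_j$ is locally constant. As $j\to\infty$, the numbers $\mu_j(P')$ decrease to the measure of the zero set of $P'$. That measure is zero by Fubini's theorem. By Dini's theorem the convergence is uniform.
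\end{proof}

We fix $j$ so that Lemma \ref{zeros} holds for all $n\le2g\max(7,2g)$, and put $L=L_j$. The type of a prime is determined by its Frobenius class in $\Gal(L/\Q)$. From now on, implied constants may depend on $L$ and $\delta$.

\subsection{Exceptional characters}
For $\tau\in\Gal(L/\Q)$, consider the primitive Hecke characters $\nu$ of the fixed field $L^\tau$ whose order divides $p[L:\Q]$. Let $b(\nu)$ be the product of the rational primes not dividing $pND$ above which $\nu$ ramifies. The conductor of $\nu$ has norm $\ll b(\nu)^{[L:\Q]}$.

We call $\nu$ \emph{exceptional} if $\nu\ne1$ and $b(\nu)\le4X^2$, and if for some interval $I$ with left endpoint $x$ we have
\begin{equation}\label{big}
\Big|\sum_{\mathbf N\mathfrak q\in I}\nu(\mathfrak q)\Big|>x\cL^{-4}.
\end{equation}
The sum runs over the primes of degree one. We define $\cE$ to be the set of integers $b(\nu)$ with $\nu$ exceptional.

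\begin{proof}[Proof of Proposition \ref{chebotarev}(1)]
By the Siegel--Walfisz theorem for Hecke characters \cite{G}, the sum in \eqref{big} is $\ll_A x(\log x)^{-A}$ when $\nu\ne1$ has conductor of norm at most $(\log x)^A$. As $\cL\le(\log x)^{1/\delta}$, every element of $\cE$ exceeds $\cL^{100}$ once $X$ is large.

Fix $\tau$, $I$ and $2\le y\le4X^2$. Let $\nu_1,\dots,\nu_n$ be the characters which satisfy \eqref{big} and have $b(\nu)\le y$. Landau's extension of the P\'olya--Vinogradov inequality \cite{L} gives constants $C,\theta>0$ such that
\[\sum_{\mathbf N\mathfrak a\le v}\nu_i(\mathfrak a)\overline{\nu_{i'}(\mathfrak a)}\ll y^Cv^{1-\theta}\qquad(i\ne i').\]
Let $w$ be the least positive integer with $x^{\theta w/2}\ge y^C$. Then $w\le\cL$ for large $X$.

The $w$-th power of the sum in \eqref{big} has the form $\sum\beta(\mathfrak a)\nu(\mathfrak a)$. Here $\beta$ is independent of $\nu$, is supported on ideals of norm at most $v=(2x)^w$, and satisfies $\sum\beta(\mathfrak a)^2\le w!([L:\Q]x)^w$. The Cauchy--Schwarz inequality, in the form used by Hal\'asz and Montgomery, gives
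\[\Big(\sum_i\Big|\sum_{\mathfrak a}\beta(\mathfrak a)\nu_i(\mathfrak a)\Big|\Big)^2\le\sum_{\mathfrak a}\beta(\mathfrak a)^2\cdot\sum_{i,i'}\Big|\sum_{\mathbf N\mathfrak a\le v}\nu_i(\mathfrak a)\overline{\nu_{i'}(\mathfrak a)}\Big|.\]
The left side is at least $n^2(x\cL^{-4})^{2w}$. Therefore
\[n^2\ll\cL^{10w}\big(n+n^2y^Cx^{-\theta w}\big)\le\cL^{10w}n+(\cL^{10}x^{-\theta/2})^wn^2.\]
The last term is $o(n^2)$. So $n\ll\cL^{10w}\le\cL^{10}y^{O(\cL^{-\delta}\log\cL)}$. Summing over $\tau$ and $I$, we obtain
\[\#\{b\in\cE:b\le y\}\ll\cL^{13}y^{O(\cL^{-\delta}\log\cL)}.\]
Taking $y=4X^2$ bounds $\#\cE$. The right side is also $\ll\cL^{13}y^{1/4}$, and $(p-1)^{\omega(b)}\ll b^{1/4}$. Summing over dyadic ranges above $\cL^{100}$ gives $\sum_{b\in\cE}(p-1)^{\omega(b)}/b\ll\cL^{-37}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chebotarev}(2)]
Let $H\subset\mathcal H(m)$ and $Z\subset\Hom(H,E^e)$ be the subspace and the thin set attached to the statement. Choose $\kappa_1,\dots,\kappa_l$ as above. In these coordinates $Z$ lies in the zero set of a polynomial $P$ over $\Omega$, of degree at most $D_0$, which we scale to be non-zero modulo $t$.

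It suffices to treat the primes $q\in I$ whose Frobenius in $\Gal(L/\Q)$ is conjugate to a fixed $\tau$ of the given type. For such $q$, the module
\[M_0/(\phi_q-1)M_0\cong W_0/(\phi_q^2-1)W_0\]
is free of rank $e$. It is a lattice in $U_q$, and $u_q(\kappa_i)$ is the class of $\kappa_i(\phi_q)$. Fix a basis of the free $\Omega/t^j$-module $M_\tau=M_0/(t^j,\tau-1)M_0$. Since $G_{L^\tau}$ acts trivially on $M_\tau$, we have a homomorphism
\[\Phi:G_{L^\tau}\to\langle\tau\rangle\times M_\tau^l=\langle\tau\rangle\times(\Omega/t^j)^{el},\qquad\sigma\mapsto\big(\sigma|_L,(\kappa_i(\sigma))_i\big).\]

The image of $\Phi$ is abelian of bounded order, and each of its characters $\nu$ has $b(\nu)\mid m$. As $m$ is typical, none of them is exceptional. By the prime ideal theorem, $L^\tau$ has $\gg x\cL^{-3}$ primes of degree one with norm in $I$. So the Frobenius elements of these primes are equidistributed in the image of $\Phi$, with error $O(\cL^{-1})$.

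The primes whose Frobenius has first coordinate $\tau$ lie above exactly the primes $q$ under consideration, with the same number above each $q$. Their second coordinates are equidistributed in a coset of $G=\Phi(G_L)$. The group $G$ is the projection of a $G_\Q$-stable subgroup of $(M_0/t^jM_0)^l$. Hence it is an $\F_p[[z]]$-module, and by Lemma \ref{image} it satisfies the hypothesis of Lemma \ref{zeros}.

Suppose that $u_q|_H\in Z$. Then $P$ vanishes on the matrix of $u_q|_H$ in every basis of $U_q$. Take $\phi_q$ to be a Frobenius at any of the primes above $q$ just described, and use a basis which lifts the fixed basis of $M_\tau$. We see that $P$ vanishes modulo $t^j$ at the second coordinate of $\Phi(\phi_q)$. By Lemma \ref{zeros}, the proportion of such $q$ is at most $\varepsilon/2+O(\cL^{-1})$, which is less than $\varepsilon$ for large $X$.
\end{proof}

\end{document}
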